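\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\Paths}{\mathit{Paths}}

\title{Planar Breadth-First Search in\\ Almost Logarithmic Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every fixed $\epsilon>0$, a breadth-first search of an undirected planar graph with $n$ vertices is shown to need only $O((\log n)^{1+\epsilon})$ bits of working memory, improving on the $O((\log n)^2)$ bits given by Savitch's theorem. The algorithm is deterministic and extends to exact shortest paths and minimum $s$-$t$ cuts with polynomially bounded weights.
\end{abstract}

\section{Introduction}

\subsection{Graph Search in Small Space}

How much working memory does a breadth-first search (BFS) need if its input is read-only and its output is write-only? For graphs with $n$ vertices, Hagerup~\cite{Hag} showed that linear time is compatible with $n\log_2 3+O((\log n)^2)$ bits, essentially the space taken by one of three colors per vertex. Much less suffices if more time is allowed. The method of Barnes, Buss, Ruzzo and Schieber~\cite{BBRS} takes polynomial time and $n/2^{\Omega(\sqrt{\log n})}$ bits, and that of Savitch~\cite{Sav} takes $O((\log n)^2)$ bits.

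Reingold~\cite{Rei} reduced the space for connectivity in undirected graphs to $O(\log n)$ bits. A BFS yields distances, however, and the distance problem is NL-complete even for undirected graphs~\cite{Tan}. A BFS of arbitrary undirected graphs with $o((\log n)^2)$ bits would therefore improve Savitch's theorem itself.

\subsection{The Planar Breadth-First-Search Problem}

We take the \emph{BFS problem} to be the following. Given an undirected graph and an order of its vertices, output for each connected component a shortest-path tree rooted at its first vertex, listing the vertices by nondecreasing depth. With $O(\log n)$ additional bits this reduces to computing distances.

For planar graphs the distance problem is not known to be NL-hard, so one may hope for a counterpart of Reingold's theorem. Thierauf and Wagner~\cite{TW}, building on~\cite{BTV}, placed the problem in unambiguous logarithmic space. Chakraborty and Tewari~\cite{CT} solved it in polynomial time with $O(n^{1/2+\epsilon})$ bits, also for directed graphs, and Meintrup~\cite{Mei} gave a linear-time BFS with $o(n)$ bits on top of a succinct encoding of the graph. Deterministic logarithmic space is known for graphs of bounded treewidth~\cite{EJT}. For planar graphs, we know of no published deterministic space bound below Savitch's.

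\subsection{The New Result and Its Ingredients}

We show that $O((\log n)^{1+\epsilon})$ bits suffice for undirected planar graphs, for every fixed $\epsilon>0$ (Theorems~\ref{thm:main} and~\ref{thm:weights}). In particular, the distance problem for these graphs is not NL-hard under logspace reductions unless $\mathrm{NL}\subseteq\mathrm{DSPACE}((\log n)^{1+\epsilon})$ for all $\epsilon>0$. The result concerns space only. The time bound that it implies, $2^{O((\log n)^{1+\epsilon})}$, is not polynomial, and directed planar graphs are not covered.

The algorithm works with a parameter $b\approx n^{1/R}$, where $R$ is a large constant. To find all distances up to $D$, it first finds the distances up to $D/b$, as well as distances in certain subgraphs that are $b$ times smaller. From these it builds planar graphs of size $b^{O(1)}$, whose distances are computed recursively and serve as estimates. Finally it turns the estimates into exact values without further recursion on planar graphs. The memory thus holds $O(R)$ of these recursive computations at a time, each on a graph of size $n^{O(1/R)}$, and the exponent of $\log n$ tends to~1 as $R$ grows.

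There are three main components:
\begin{itemize}
\item An algorithm for iterated $(\min,+)$ products of Monge matrices in almost logarithmic space (Section~\ref{sec:monge}).
\item A construction, from estimates, of curves that an unknown shortest path crosses only once. It turns a planar graph into a Monge product (Section~\ref{sec:exact}).
\item A reduction of approximate planar distances to exact distances in much smaller planar graphs (Section~\ref{sec:bfs}).
\end{itemize}

Apart from the results quoted in Section~\ref{sec:prelim}, several ideas are borrowed. They are the Monge property of planar distances (see~\cite{FR}), scaling with potentials~\cite{Gab}, the enlargement and sweeping of pseudoline arrangements~\cite{Lev,EG}, shifting~\cite{Bak}, and path separators with portals~\cite{Tho}. Our separators use an entropy argument from~\cite{BDKY} and min-hashing~\cite{Bro}, and random walks were used to partition minor-free graphs in~\cite{KSS}. The random contraction in Lemma~\ref{lem:crude} follows the connected 0-extensions of~\cite{EGK}.

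\section{Preliminaries}
\label{sec:prelim}

Graphs are simple, undirected and unweighted unless we say otherwise, and $d$ denotes distance.

We describe computations as a constant number of \emph{rounds}, each of which maps a table of polynomial size to another. The tables are not stored. Their bits are recomputed on demand, so the space needed is the sum of that of the rounds, plus $O(\log n)$ bits per round. A round may apply a subroutine to polynomially many independent inputs, and the space of the subroutine is then counted only once. In particular, we can try all values of a parameter of $O(\log n)$ bits. A computation is \emph{light} if, for every fixed $\epsilon>0$, it can be done with $O((\log n)^{1+\epsilon})$ bits.

\begin{lemma}
\label{lem:log}
The following can be done in logarithmic space:
\begin{itemize}
\item[(a)] finding components, paths and spanning forests in undirected graphs~\cite{Rei};
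\item[(b)] embedding a planar graph~\cite{AM,Rei};
\item[(c)] deciding reachability in a planar acyclic digraph with one source~\cite{ABCDR};
\item[(d)] splitting an $m$-node tree of degree at most~3 into components of size at most $s$ by deleting $O(m/s)$ edges.
\end{itemize}
\end{lemma}

For (d), root the tree and delete the edges at its $s$-critical nodes~\cite{GMT}. These are the inner nodes at which the subtree size, divided by $s$ and rounded up, is larger than at every child.

\begin{lemma}[\cite{AKM}, Theorem 1.1]
\label{lem:walk}
In an undirected multigraph of size $n^{O(1)}$, the probability that a random walk of a given length $n^{O(1)}$ leads from one given vertex to another can be approximated to within $1/n^{c}$, for any fixed $c$, with $\log n\,(\log\log n)^{O(1)}$ bits.
\end{lemma}

\begin{lemma}[\cite{LT}]
\label{lem:lt}
Every $m$-vertex planar graph of degree at most~3 has $O(m/\sqrt s)$ edges whose deletion leaves components of size at most~$s$.
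\end{lemma}

To \emph{chop} a graph with width $s$ and offset $a$ is to choose a root in each component and delete the edges between distances $i$ and $i+1$ from the root, for all $i\equiv a\pmod s$.

\begin{lemma}[\cite{KPR}]
\label{lem:kpr}
If a planar graph is chopped a suitable constant number of times with width $s$ and arbitrary offsets, any two vertices that remain connected have distance $O(s)$ in the original graph.
\end{lemma}

Number the vertices $1,2,\ldots$. The \emph{canonical path} between $x$ and $y$ is the shortest path that maximizes the sum of $2^z$ over its vertices $z$. It is the unique shortest path if each edge $\{z,z'\}$ is given the \emph{perturbed length} $1-\iota(2^z+2^{z'})$, for a tiny $\iota>0$. Hence subpaths of canonical paths are canonical, and two canonical paths have a connected or empty intersection.

The canonical path passes through the largest $z\ne x,y$ with $d(x,z)+d(z,y)=d(x,y)$. By repeatedly replacing $x$ or $y$ by this $z$, we can find its $i$th vertex in logarithmic space, given the distances that are at most $d(x,y)$.

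\section{Shortest Paths in Monge Chains}
\label{sec:monge}

A \emph{chain} with $h$ \emph{steps} consists of \emph{rows} $V_0,\ldots,V_h$, each ordered from left to right, and a length $A(x,y)\in\{1,2,\ldots\}\cup\{\infty\}$ for every edge $(x,y)\in V_{i-1}\times V_i$. The lengths must satisfy the \emph{Monge inequality}
\begin{equation}
\label{eq:monge}
A(x,y)+A(x',y')\le A(x,y')+A(x',y)\qquad(x\le x',\ y\le y').
\end{equation}
The \emph{width} is the size of a largest row. A path has one vertex in each of some consecutive rows. A \emph{subchain} $\Omega$ consists of subsets of some consecutive rows, and $d_\Omega$ denotes distance within it. The distances between any two rows again satisfy~\eqref{eq:monge}, since two paths with inverted ends can be uncrossed at some step.

For the recursion we need a version of the problem with inexact input. Fix an integer $g\ge2$ and put $r=c_0g$, where $c_0$ is the absolute constant of Lemma~\ref{lem:cand} below. Let $\kappa\ge256$ be a power of~2 with $\kappa^{g-1}\ge32^g\,256^r$. For $b$ of the form $2^{g^i}$, the \emph{task} $\mathcal T(b)$ concerns a chain with at most $b$ steps and width at most $b^r$. Its lengths are hidden, and we are given estimates $\tilde A$ with
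\[
A\le\tilde A\le(1+\kappa b^{-3})A .
\]
The finite estimates are integers of at most $\beta$ bits, where $\kappa\le\beta\le b$. A path from $x$ to $y$ in a subchain $\Omega$ is \emph{$\delta$-good} if its estimated length is at most $(1+\delta)d_\Omega(x,y)$. The task is to find, in the whole chain, $b^{-2}$-good paths for all pairs at finite distance. In this section logarithmic space means $O(\log b)$ bits, and exponents written as $O(1)$ do not depend on~$g$.

\subsection{Boxes and Their Properties}

\begin{lemma}
\label{lem:boxes}
Given a subchain $\Omega$ of width at most $b^i$, where $i\ge1$, we can compute in logarithmic space $b^{O(1)}$ subchains of $\Omega$ of width at most $b^{i-1}$, called \emph{boxes}, some of them labeled with a \emph{scale} $K$, such that the following holds.
\begin{itemize}
\item[(a)] Let $x,x'$ be in the first and $y,y'$ in the last row of a box $\tau$ of scale $K$. If $d_\tau(x,y)\le2K$ and $d_\tau(x',y')\le2K$, then $d_\tau(x,y')\le6K$.
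\item[(b)] Every path of finite length in $\Omega$ is a concatenation $P_1\cdots P_m$ of paths that each run through a box from its first to its last row. For $j<m$, the box of $P_j$ has a scale $K_j$ with $|P_j|\le K_j\le2|P_j|$, where $|P_j|$ is the length of $P_j$.
\end{itemize}
\end{lemma}

\begin{proof}
Divide each row into at most $b$ intervals of size at most $b^{i-1}$. The scales are powers of~2, and $O(b)$ of them cover all finite path lengths. At scale $K$, an edge is \emph{cheap} if its estimate is at most $2K$.

A \emph{left ray} at scale $K$ starts at the last vertex $z_t$ of an interval in some row $t$ and is continued backwards. The threshold $z_{j-1}$ is the largest $x$ that has a cheap edge to some $y\le z_j$, or $-\infty$ if there is none. An edge $(x,y)$ in step $j$ \emph{crosses} the ray if $x\le z_{j-1}$ and $y>z_j$. For a cheap edge that does not cross it, we have $x\le z_{j-1}$ if and only if $y\le z_j$. So if a path of cheap edges crosses no left ray, all intervals that it visits are determined by the position of its first vertex among the $O(b^2)$ thresholds in that row. Call the resulting sequence of intervals a \emph{tube}. Define right rays and their tubes symmetrically.

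A box consists of a tube, of any scale and on any range of rows, followed by one arbitrary interval in the next row. A box of scale $K$ is obtained from such a box by choosing a left and a right ray at scale $K$ and a step for each. We then delete the vertices that violate the two inequalities in the definition of crossing, so that every path through the box crosses both rays in the chosen steps. There are $b^{O(1)}$ boxes.

For (b), let the scale of a path be its length rounded up to a power of~2. At that scale all its edges are cheap. Call the path \emph{mixed} if, at its own scale, it crosses both a left and a right ray. Repeatedly cut off a shortest mixed prefix of the given path, until no such prefix exists. Each part, without its last edge, is not mixed and so lies in a tube. This gives~(b).

For (a), let $P$ and $P'$ be shortest paths in $\tau$ from $x$ to $y$ and from $x'$ to $y'$. It suffices to find a step in which their edges $(a,c)$ and $(a',c')$ satisfy
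\[
A(a,c')\le A(a,c)+A(a',c')+2K .
\]
If the paths meet or change order, this follows from~\eqref{eq:monge}. Suppose that $P'$ is strictly left of $P$ throughout, and consider the step $j$ in which both cross the left ray. There is a cheap edge $(z_{j-1},c^*)$ of $\Omega$ with $a'<a\le z_{j-1}$ and $c^*\le z_j<c'<c$. Two applications of~\eqref{eq:monge} give $A(a,c^*)\le A(a,c)+2K$ and $A(a,c')\le A(a',c')+A(a,c^*)$. If $P'$ is strictly right of $P$, use the right ray.
\end{proof}

\begin{lemma}
\label{lem:cand}
Let $b^{-3}\le\delta\le1$, and let $u,v\in\Omega$ be at finite distance and at most $h$ steps apart. Suppose that in every box we are given $\delta$-good paths for all pairs at finite distance that are at most $h$ steps apart. Then we can select, in logarithmic space, at most $b^{c_0}$ \emph{candidates} in each row such that some path from $u$ to $v$ through candidates has length at most $(1+77\delta)d_\Omega(u,v)$. Here $c_0\ge1$ is an absolute integer constant.
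\end{lemma}

\begin{proof}
Write $\tilde d_\tau$ for the estimated lengths of the given paths. For a box $\tau$ of scale $K$ with at most $h$ steps, let $X_\tau$ and $Y_\tau$ consist of the vertices $x$ in its first row and $y$ in its last row that occur in a pair with $\tilde d_\tau(x,y)\le2K$. By Lemma~\ref{lem:boxes}(a), $d_\tau\le6K$ on $X_\tau\times Y_\tau$.

Let $y^-$ and $y^+$ be the extreme elements of $Y_\tau$, and put $\alpha(x)=d_\tau(x,y^-)-d_\tau(x,y^+)$. We know $\alpha$ to within $6\delta K$, so we can divide $X_\tau$ into $O(1/\delta)$ classes within which $\alpha$ varies by at most $13\delta K$. By~\eqref{eq:monge}, $d_\tau(x,\cdot)-d_\tau(x^*,\cdot)$ is monotone on $Y_\tau$. Hence it varies by at most $13\delta K$ if $x$ and $x^*$ are in the same class. Divide $Y_\tau$ into classes symmetrically, and choose a representative of every class.

Consider two such boxes $\tau,\tau'$, of scales $K,K'$, where $\tau'$ begins in the row in which $\tau$ ends. For all representatives $x^*\in X_\tau$ and $z^*\in Y_{\tau'}$, choose $y^*\in Y_\tau\cap X_{\tau'}$, if this set is nonempty, to minimize $\tilde d_\tau(x^*,y^*)+\tilde d_{\tau'}(y^*,z^*)$, and call it a \emph{pin}. For $x$ and $z$ in the classes of $x^*$ and $z^*$ and every $y\in Y_\tau\cap X_{\tau'}$, we obtain
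\begin{equation}
\label{eq:pin}
d_\tau(x,y^*)+d_{\tau'}(y^*,z)\le d_\tau(x,y)+d_{\tau'}(y,z)+19\delta(K+K').
\end{equation}
Let $u$ and $v$ be pins as well. For each pair of pins, choose a connecting concatenation of at most three given paths that has minimum estimated length, if there is one. The candidates are the vertices on these $b^{O(1)}$ concatenations.

Decompose a shortest path from $u$ to $v$ as in Lemma~\ref{lem:boxes}(b). For $j<m$ the ends of $P_j$ lie in the sets $X_\tau$ and $Y_\tau$ of its box. Apply~\eqref{eq:pin} to $P_1P_2$, $P_3P_4$, and so on, as long as both parts precede $P_m$. The length grows by a factor of at most $1+38\delta$, and consecutive pins on the new path are at most three boxes apart. Replacing what lies between them by the chosen concatenations costs another factor of at most $1+\delta$, and $(1+\delta)(1+38\delta)\le1+77\delta$.
\end{proof}

\subsection{The Recursive Procedure}

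If $b<\beta^g$, we solve $\mathcal T(b)$ by finding shortest paths with respect to $\tilde A$ through repeated squaring. This takes $O((\log\beta)^2)$ bits. Otherwise we reduce $\mathcal T(b)$ to $\mathcal T(p)$, where $p=b^{1/g}\ge\beta$.

The procedure $\Paths(\Omega,j,\delta)$, where $\delta\le4p^{-2}$ is a power of~2, finds $\delta$-good paths in $\Omega$ for all pairs at finite distance that are at most $p^j$ steps apart. We call it on the whole chain with $j=g$ and $\delta=b^{-2}$. If $j=0$ or $\Omega$ has width at most~1, it returns the only possible paths. Otherwise it calls
\begin{itemize}
\item[(i)] $\Paths(\tau,j,\delta/256)$ for every box $\tau$ of $\Omega$,
\item[(ii)] $\Paths(\Omega,j-1,\delta')$, where $\delta'=\kappa\delta/(32p)$, and
\item[(iii)] $\Paths(\Omega,j,\min\{p\delta/16,\,4p^{-2}\})$, provided that $\delta<4p^{-2}$.
\end{itemize}

A sequence of nested calls contains at most $r$ calls of type (i) and $g$ of type (ii). By the choice of $\kappa$, these together decrease $\delta$ by a factor of at most $b/\kappa$. Thus $\delta\ge\kappa b^{-3}$ throughout, which makes the base cases correct. A call of type (iii) either multiplies $\delta$ by $p/16\ge b^{1/(2g)}$, which can happen at most $6g$ times, or is not directly followed by another call of type (iii). The nesting depth is therefore at most $2r+8g+1\le11r$.

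It remains to find a $\delta$-good path for one pair $(u,v)$. Put $d=d_\Omega(u,v)$. Choose rows, beginning with that of $u$ and ending with that of $v$, that divide the steps between them into at most $p$ groups of at most $p^{j-1}$ steps. In these rows keep only the candidates provided by (i) and Lemma~\ref{lem:cand}. With the distances $d_\Omega$ as lengths, they form a chain with at most $p$ steps and width at most $b^{c_0}=p^r$. In it, $u$ and $v$ have distance at most $(1+\delta/2)d$. Call (ii) supplies estimates of the lengths with relative error $\delta'$, and paths that realize the estimates.

If $\delta=4p^{-2}$, then $\delta'\le\kappa p^{-3}$, and we apply $\mathcal T(p)$ directly. The result is $\delta$-good because $(1+p^{-2})(1+\delta/2)\le1+\delta$.

Otherwise put $e=p^2\delta/16<1/4$. Call (iii) yields $(e/p)$-good paths from $u$. Let $D$ be the estimated length of the one to $v$. Let $\phi(y)$ be the minimum of $D$ and the estimated length of the one to $y$ (so $\phi(y)=D$ if there is none). Then $\phi(y)$ exceeds $\min\{D,d_\Omega(u,y)\}$ by an amount between $0$ and $eD/p$. Consequently the new lengths
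\[
B(x,y)=(1+e)\,d_\Omega(x,y)+\phi(x)-\phi(y)+eD/p
\]
satisfy $B\ge e\,d_\Omega$. They also satisfy~\eqref{eq:monge}, and they become integers when multiplied by $p/e$. Substituting the estimates from (ii) for $d_\Omega$ gives estimates of $B$ with relative error at most $2\delta'/e=\kappa p^{-3}$, so $\mathcal T(p)$ applies.

The new length of a path from $u$ to $v$ is $1+e$ times its old length plus a constant, and the same holds for estimated lengths. The constant is at most $-(1-e)D\le-(1-e)d$. The new optimum is thus at most
\[
(1+e)(1+\delta/2)d-(1-e)d\le3ed .
\]
The path returned by $\mathcal T(p)$ therefore has an old estimated length of at most $(1+\delta/2)d+3ed/p^2\le(1+\delta)d$, as required.

There are polynomially many calls of $\Paths$. Their parameters depend only on the input, and they can be executed bottom-up in $11r$ rounds, each using $\mathcal T(p)$ on independent inputs. The space $s(b)$ for $\mathcal T(b)$ hence satisfies
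\[
s(b)\le11c_0g\cdot s(b^{1/g})+O(\log b).
\]
A level of this recursion adds $O(\log b)$ bits to the numbers, and these amounts decrease geometrically. So if the original numbers have $O(\log b)$ bits, one value $\beta=O(\log b)$ serves all levels, and
\[
s(b)=O\bigl((\log b)^{1+\log_g(11c_0)}(\log\log b)^2\bigr).
\]
If the lengths are given exactly and $b$ exceeds all finite path lengths, a $b^{-2}$-good path is shortest. Lengths of zero can be admitted by adding~1 to all lengths. Taking $g$ large, we obtain the following.

\begin{theorem}
\label{thm:monge}
Shortest paths in a chain whose size and finite nonnegative integer lengths are polynomial in $n$ can be found by a light computation.
\end{theorem}

\section{The Passage from Estimates to Exact Distances}
\label{sec:exact}

This section proves the following lemma.

\begin{lemma}
\label{lem:exact}
Let $G$ be a plane graph with at most $n$ vertices, and let $b\le D\le n^{O(1)}$ be powers of~2, with $b$ larger than a suitable constant. Suppose that we are given all distances that are at most $D/b$. Suppose that we are also given integral or infinite estimates $\tilde d\ge d$ such that $\tilde d\le d+D/b^4$ for all pairs with $d\le D$. Then a light computation finds all distances that are at most $D$.
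\end{lemma}

\subsection{Wires and Their Properties}
\label{sec:wires}

Thicken a plane graph by replacing every vertex and every edge by a small disk, its \emph{cell}. A \emph{strip} is the region between two disjoint curves that run from the far west to the far east. Consider polynomially many simple paths that lead through a strip from its southern to its northern boundary, such that any two have a connected or empty intersection.

In logarithmic space we redraw each path as a \emph{wire} through its cells. In the cell of an edge the wires are parallel and keep to the right of those of the opposite direction. To order two wires of the same direction, we follow their paths backwards to the vertex at which they part and choose the order that avoids a crossing there. If they never part, we use a fixed order. In the cell of a vertex the wires are straight segments in general position.

Two wires that share a subpath in the same direction can cross only at its last vertex. If they share it in opposite directions, they can cross only at its two ends. They cannot cross at both, since the second wire would then be trapped between its own beginning, the first wire and the southern boundary. Hence \emph{any two wires cross at most once}.

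\begin{lemma}
\label{lem:wires}
\begin{itemize}
\item[(a)] Let $U$ be the strip, or a disk in it that meets each wire in at most one arc. Any two points of $U$ off the wires can be joined within $U$ by a curve that crosses each wire at most once.
\item[(b)] The digraph formed by the wires and their crossings is acyclic, and reachability in it can be decided in logarithmic space.
\item[(c)] In logarithmic space we can construct a chain whose first and last rows are the start points and the end points of the paths, ordered from west to east. Each given path corresponds to a path of the same length in the chain. Each path of finite length through the chain corresponds to a walk of the same length in the graph.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Take a curve with the fewest crossings, and suppose that $x$ and $y$ are successive crossings of it with the same wire. Another wire crosses this wire between $x$ and $y$ at most once. If it does, then by parity it also crosses the curve between $x$ and $y$. Rerouting the curve alongside the wire therefore saves crossings, a contradiction.

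(b) Choose a point inside a simple directed cycle. By (a) there are curves from the far west to this point and from there to the far east that cross wires only from their western to their eastern side. But entering and leaving the cycle require crossings in opposite directions. So there is no cycle. For reachability, add a source south of the strip and use Lemma~\ref{lem:log}(c).

(c) Sort the crossings by their number of ancestors and sweep a curve over them in this order. The two wires of the next crossing are neighbors on the sweep curve, as a wire between them would have to cross one of them earlier. Each position of the curve gives a row that consists of the wires in their current order.

Consider the step that passes a crossing in the cell of a vertex $z$. Each of its two wires has an edge to both of them. The length of these edges is that of the wire's path from its previous crossing, or its start, to $z$. Every other wire has an edge of length~0 to itself. An initial step joins each start point to its wires at length~0, and a final step joins each wire to its end point at the remaining length. All other lengths are $\infty$. For $x<x'$ and $y<y'$, the right side of~\eqref{eq:monge} is finite only for the two wires of a crossing, and then equality holds.
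\end{proof}

\subsection{Levels and Tracks}

We turn to Lemma~\ref{lem:exact}. If $D<b^4$, the estimates are already exact. So let $D\ge b^4$ and put
\[
\Delta=D/b^3,\qquad L=9b,\qquad\sigma=52L\Delta,\qquad\rho=D/(8b).
\]
For large $b$ the estimates have error at most $\Delta/4$, and $\rho\ge10\sigma$.

Fix $u$ and $v$ with $d(u,v)\le D$. We may assume that $G$ is connected and that $d(u,v)>8\rho$. We will compute $L$ candidate walks from $u$ to $v$, one of which is shortest. Since walks can be checked, it does no harm that the construction may fail for other pairs. Let $P$ be the unknown canonical path from $u$ to $v$, and call $f(z)=d(u,z)$ the \emph{height} of $z$. Heights are used only in the analysis.

A \emph{track} is a subpath of a canonical path from some $x$ to some $y$ with
\[
d(x,y)\le8\rho\quad\text{and}\quad\tilde d(u,x)+d(x,y)+\tilde d(y,v)\le\tilde d(u,v)+\Delta/2 .
\]
We can list all tracks. Every subpath of $P$ of length at most $8\rho$ is one. If $z$ precedes or equals $z'$ on a track, then $f(z)+d(z,z')+d(z',v)\le d(u,v)+3\Delta/4$, and therefore
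\begin{equation}
\label{eq:up}
f(z')\ge f(z)+d(z,z')-\Delta .
\end{equation}

For an integer $t$ with $\rho\le t<\tilde d(u,v)$, let $N_t$ be the component of $v$ in the subgraph induced by $\{z:\tilde d(u,z)>t\}$. Let $S_t$ be the component of $u$ in $G-N_t$. Both $S_t$ and its complement are connected, so a simple closed \emph{level curve} $\lambda_t$ crosses exactly the edges between them. We call the side of $u$ \emph{south}. The level curves have two properties.
\begin{itemize}
\item The ends of an edge crossed by $\lambda_t$ have heights within $\Delta$ of $t$. Indeed, one has $\tilde d(u,\cdot)\le t$ and the other has $\tilde d(u,\cdot)>t$.
\item A track vertex $z$ is south of $\lambda_t$ if $f(z)\le t-\Delta$, and north of it if $f(z)\ge t+\Delta$. In the first case a shortest path from $u$ to $z$ avoids $N_t$. In the second, all heights on a shortest path from $z$ to $v$ are at least $d(u,v)-d(z,v)\ge f(z)-3\Delta/4>t$.
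\end{itemize}
The sets $S_t$ are nested, and the distinct values of $t$ used below differ by at least $5\Delta$. We can therefore draw the level curves disjointly.

Delete the points $u$ and $v$ from the sphere and pass to the universal cover of the resulting cylinder. The level curves become curves from the far west to the far east. Concretely, cut along a curve from $u$ to $v$ that crosses each edge at most once, and glue together $2n+1$ consecutive copies of $G-\{u,v\}$. The resulting plane graph $G^*$ contains a lift of the interior of $P$, which we fix and again call $P$. From now on, tracks are lifts to $G^*$.

With the perturbed lengths, a track is the unique shortest path between its ends in $G^*$, because any other path projects to a different walk in $G$. So its intersection with another track, or with any other such shortest path, is connected or empty.

\subsection{Curves That Are Crossed Only Once}

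The \emph{levels} are the numbers $t=3\rho,4\rho,\ldots$ with $t+3\rho\le\tilde d(u,v)$. There are fewer than $L$ of them. Fix a level $t$.

A \emph{chord} is the part inside the strip between $\lambda_{t-2\rho}$ and $\lambda_{t+2\rho}$ of a track that crosses the first curve with its first edge, the second with its last edge, and neither in between. The \emph{core} of a chord is its part from its last crossing of $\lambda_{t-5\Delta}$ to its next crossing of $\lambda_{t+5\Delta}$. Let $\Theta$ be the strip between these two curves. By~\eqref{eq:up}, cores have length at most $13\Delta$. The path $P$ contains exactly one chord.

We divide the cores into \emph{layers} according to their start points on $\lambda_{t-5\Delta}$. Let $p_1$ be the westernmost start point. Given $p_i$, consider the easternmost start point of a core that meets a core starting at or west of $p_i$. If this point is east of $p_i$, it is $p_{i+1}$. Otherwise $p_{i+1}$ is the next start point after $p_i$. Layer~1 consists of the cores that start at $p_1$, and layer $i+1$ of those that start in $(p_i,p_{i+1}]$. The layers can be computed in logarithmic space.

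Cores that meet are in equal or adjacent layers. Moreover, any two points on cores of one layer are within distance $52\Delta$ in $G^*$. Indeed, either these cores all have the same start point, or they start between two cores that meet, and then each of them meets one of those two.

Given a \emph{shift} $a\in\{0,\ldots,L-1\}$, discard the chords whose layer is congruent to $a$ modulo~$L$. Each level discards the chord of $P$ for just one shift. Thus \emph{some shift keeps the chords of $P$ at all levels}.

\begin{lemma}
\label{lem:curve}
For every level $t$ and every shift, we can compute in logarithmic space a simple curve $\mu_t$ from the far west to the far east, between $\lambda_{t-3\sigma}$ and $\lambda_{t+3\sigma}$, with the following property. Every kept chord consists of an initial part on or south of $\mu_t$, followed by a final part on or north of $\mu_t$. The curve meets $G^*$ only in vertices, edge midpoints and half-edges.
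\end{lemma}

\begin{proof}
Draw the kept chords as wires. We first show that a suitable curve for the wires exists, then compute one, and finally transfer it to $G^*$.

\emph{Existence.} Call the connected components of the union of the kept cores \emph{lanes}, and number them from west to east. A lane involves fewer than $L$ consecutive layers, so any two of its vertices are within distance $\sigma$ in $G^*$.

The western envelope of the wires of lane $j$ (restricted to their cores) leads across $\Theta$, and so it visits the cell of a vertex of height $t$. Choose a point $\alpha_j$ in that cell just west of the envelope. Choose $\alpha'_j$ likewise just east of the eastern envelope. Within $\Theta$, the point $\alpha_j$ is east of exactly the cores of lanes $1,\ldots,j-1$, and $\alpha'_j$ is east of exactly those of lanes $1,\ldots,j$.

The same is true for the complete wires. To see this, replace the part of a wire before its core by a curve with the same ends that runs south of $\Theta$. By~\eqref{eq:up}, the replaced part has heights at most $t-3\Delta$. Each chosen point is joined to the northern boundary of the large strip along a chord, at heights at least $t-\Delta$. This connection avoids the old and the new part, so the replacement does not change the side on which the point lies. The part after the core is treated symmetrically.

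Let $\gamma_j$ be a shortest path in $G^*$, with perturbed lengths, between the vertices whose cells contain $\alpha_j$ and $\alpha'_j$. Its heights are within $\sigma$ of $t$. Its cells form a disk that meets each wire in at most one arc. By Lemma~\ref{lem:wires}(a), a curve in this disk leads from $\alpha_j$ to $\alpha'_j$ and crosses exactly the wires of lane $j$, once each. By the same lemma we can join $\alpha'_j$ to $\alpha_{j+1}$ without any crossing, and similarly reach the far west and the far east.

The combined curve crosses every wire exactly once, at a height within $\sigma$ of $t$. Any loop of it crosses no wire and can be erased. By~\eqref{eq:up}, wire points south of $\lambda_{t-2\sigma}$ come before the crossing on their wire, and those north of $\lambda_{t+2\sigma}$ come after it. All wires cross the curve northwards. Hence no directed path along the wires leads from north of $\lambda_{t+2\sigma}$ to south of $\lambda_{t-2\sigma}$.

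\emph{Computation.} Use Lemma~\ref{lem:wires}(b) to find the set $B$ of wire points from which a directed path leads to a point south of $\lambda_{t-2\sigma}$. On each wire, $B$ is an initial segment, and it contains no point north of $\lambda_{t+2\sigma}$. Contract the region south of $\lambda_{t-2\sigma}$ to one vertex and the region north of $\lambda_{t+2\sigma}$ to another. In the resulting plane graph of wires, $B$ and its complement are both connected. The edges between them thus form a simple dual cycle that separates the two contracted vertices. This is a simple curve $\mu$ from the far west to the far east, between the two level curves, that crosses each wire once. We trace it through the cells using Lemma~\ref{lem:log}(a).

\emph{Transfer.} Follow $\mu$ from the west. Whenever it enters a cell, continue inside that cell directly to the last point at which $\mu$ leaves it. Each shortcut keeps $\mu$ simple. It also preserves the property that every kept chord can be drawn through its cells so as to cross $\mu$ exactly once. Indeed, at most one crossing remains outside the cell, the drawing inside the cell can be changed to have at most one, and the total is odd. In the end $\mu$ visits every cell at most once. Contracting the cells to their vertices and edge midpoints gives $\mu_t$.
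\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:exact}]
For each shift, compute the curves $\mu_t$. They are disjoint because $\rho\ge10\sigma$. For consecutive levels $t$ and $t+\rho$, collect all subpaths of tracks, allowing half-edges, that lead from $\mu_t$ to $\mu_{t+\rho}$ within the closed strip between them. Attach edges of length~0 that lead out of the strip at their ends. In a slightly wider strip these paths satisfy the assumptions of Section~\ref{sec:wires}, and Lemma~\ref{lem:wires}(c) gives a chain. Concatenate the chains of all strips, keeping on each $\mu_t$ the points common to the two adjacent chains, and double the lengths to make them integral.

Apply Theorem~\ref{thm:monge}. Among all $x$ in the first row and $y$ in the last, choose a pair that minimizes $d(u,x)+d(y,v)$ plus the undoubled chain distance from $x$ to $y$. The first two terms refer to the projections to $G$ and are taken from the given distances, or count as $\infty$ if unavailable. This yields a walk from $u$ to $v$.

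Consider a shift that keeps all chords of $P$. For each level $t$, Lemma~\ref{lem:curve} splits the chord of $P$ at a point of $\mu_t$, whose height is within $4\sigma$ of $t$. The part of $P$ between the splitting points for $t$ and $t+\rho$ is contained in both chords. It therefore lies between $\mu_t$ and $\mu_{t+\rho}$ and is one of the collected paths. The first splitting point is within distance $5\rho$ of $u$, and the last is within $5\rho$ of $v$. So the walk found for this shift is no longer than $P$.
\end{proof}

\section{BFS Algorithms for Planar Graphs}
\label{sec:bfs}

Let $S(\ell)$ be the space used by the algorithm under construction to compute distances in planar graphs with at most $n=2^\ell$ vertices and at most $n$ edges. We fix two constants $R\le R'$ later and assume that $n$ is large relative to them. Smaller graphs are handled by Savitch's algorithm.

\subsection{Crude Approximations}

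\begin{lemma}
\label{lem:sep}
Let $\log n\le k\le n$. In a planar graph with $m\le n$ vertices, a light computation finds a set $X$ of at most $m/k$ vertices after whose removal every component is incident to at most $k^{23}$ edges of the graph.
\end{lemma}

\begin{proof}
Replace each vertex by a path with one copy per incident edge, so as to obtain a planar graph of degree at most~3 with $O(m)$ vertices. We partition this graph into classes of size at most $Q=k^{23}$, with $O(m/k^{3/2})$ edges between classes. Then $X$ can be the set of vertices that have a copy incident to such an edge.

Consider the random walk that follows each incident edge with probability $1/6$ and otherwise stays put. Its matrix $M$ is symmetric. Let $p^t_x$ be its distribution after $t$ steps from $x$. With $H$ denoting entropy and $\mathrm{KL}$ relative entropy,
\[
H(p_x^{t+1})-\sum_yM_{xy}H(p_y^t)=\sum_yM_{xy}\,\mathrm{KL}(p_y^t\,\|\,p_x^{t+1}).
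\]
By Pinsker's inequality and the triangle inequality, the right side is $\Omega(\|p_x^t-p_y^t\|_1^2)$ for every neighbor $y$ of $x$. Summed over all $x$ and all $t<k^7$, the left side telescopes to $O(m\log n)$. By Cauchy--Schwarz, some $t<k^7$ therefore has $\sum_{\{x,y\}}\|p_x^t-p_y^t\|_1=O(m/k^3)$, where the sum is over the edges.

Use Lemma~\ref{lem:walk} to compute integers $q_x(z)\ge0$ with $Qp_x^t(z)-2\le q_x(z)\le Qp_x^t(z)$. Apply Lemma~\ref{lem:lt}, for the analysis only, with $s=k^{20}$. A walk from a uniformly random vertex leaves its component within $t$ steps with probability $O(k^{-3})$. Hence
\[
\sum_x\|Qp_x^t-q_x\|_1=O(ms+mQ/k^3)=O(mQ/k^3).
\]
Put $A_x=\{(z,i):1\le i\le q_x(z)\}$. Then $\sum_{\{x,y\}}|A_x\triangle A_y|=O(mQ/k^3)$, and all but $O(m/k^3)$ edges have $|A_x\cap A_y|\ge Q/2$. Since $M$ is symmetric, each pair $(z,i)$ belongs to at most $Q$ sets.

Hash the pairs, pairwise independently, to a sufficiently fine grid in $[0,1)$. Classify $x$ by the element of $A_x$ with the least hash value, breaking ties in a fixed order. If $A_x$ is empty, $x$ forms its own class. All classes have size at most $Q$.

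Let $\eta=k^{3/2}/Q$. An edge $\{x,y\}$ joins different classes only if no element of $A_x\cap A_y$ hashes below $\eta$ or some element of $A_x\triangle A_y$ does. By Chebyshev's inequality and a union bound, this has probability $O(1/(\eta|A_x\cap A_y|)+\eta|A_x\triangle A_y|)$. The expected number of such edges is thus $O(m/k^{3/2})$. We try all $t$ and all hash functions, which have $O(\log n)$-bit descriptions, and keep the best partition.
\end{proof}

\begin{lemma}
\label{lem:crude}
For all connected pairs $u,v$ we can find a walk from $u$ to $v$ of length at most $n^{1/R}d(u,v)$, using the space of a light computation plus $CR'\cdot S(C\ell/R')$ bits. Here $C$ is an absolute constant.
\end{lemma}

\begin{proof}
Let $k=\lceil n^{1/R'}\rceil$, $s=k^{23}$ and $\theta=\lceil n^{1/(4RR')}\rceil$. We shrink the component of $u$ and $v$ in phases. The current graph is planar, and each edge $e$ stands for a walk in the input graph, whose length is the \emph{weight} $w(e)\ge1$. A phase applies Lemma~\ref{lem:sep} and calls the vertices in $X\cup\{u,v\}$ \emph{terminals}. A \emph{piece} is a component of the nonterminals together with its at most $s$ incident edges and their ends.

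For a piece and a scale $K$ we define a random set of \emph{cut} edges. First cut all edges of weight above $K$. Replace every other edge $e$ by a path of $\lfloor w(e)s/K\rfloor$ unit edges, contracting it if this number is~0. Apply Lemma~\ref{lem:kpr} with width $s$ and random offsets, and cut $e$ if one of its unit edges is deleted. Then $e$ is cut with probability $O(w(e)/K)$. Two vertices connected by uncut edges have distance $O(s)$ in the unit graph. A shortest path there expands to a simple path of weight $O(K)$ in the piece, since each of its at most $s$ edges has lost less than $K/s$ through rounding.

We do this for $K=\theta,\ldots,\theta^{J-1}$, where $J\ge1$ is least such that $\theta^J$ bounds the total weight. For $K=\theta^J$ we cut nothing and use arbitrary simple paths. All pieces and scales are independent inputs, so this takes an absolute constant number of rounds of distance computations in planar graphs of size $O(s^2)$.

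Next we assign vertices to terminals, starting with each terminal assigned to itself. In step $j=1,\ldots,J$, consider the edges not cut at scale $\theta^j$. Each component that they form on the unassigned vertices is assigned as a whole if it has such an edge to an assigned vertex, namely to the terminal of one such vertex. In the end all vertices are assigned, and the class of each terminal is connected. A vertex assigned in step $j$ comes with a walk of weight $O(\theta^j)$ to its terminal.

Contract the classes. An edge $e$ between different classes now stands for itself together with the walks from its ends to their terminals. Of parallel edges we keep a lightest. Let $j$ be the later of the steps in which the ends of $e$ were assigned, with terminals counting as step~0. If $j>1$, then $e$ was cut at scale $\theta^j$ (if both ends were assigned in step $j$) or at scale $\theta^{j-1}$ (otherwise). The expected new weight of $e$ is therefore at most
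\[
w(e)+O(\theta)+\sum_{i<J}O(\theta^{i+1})\cdot O(w(e)/\theta^i)=O(J\theta\,w(e)).
\]
This bound uses only linearity of expectation, so all pieces and scales may share their offsets. Some choice of $O(\log n)$ bits thus increases the distance of $u$ and $v$ by a factor of $O(J\theta)$.

A phase reduces the number of vertices from $m$ to at most $m/k+2$. After at most $R'+1$ phases only $u$ and $v$ are left. All weights stay polynomial, so $J$ is bounded by a constant. For some choice of offsets the final edge stands for a walk of length $(O(J\theta))^{R'+1}d(u,v)\le n^{1/R}d(u,v)$. We try all choices.
\end{proof}

\subsection{The Exact Algorithm}

Put $b=2^{\lceil\ell/R\rceil}$. An \emph{instance} $(G,N,D)$ consists of powers $N$ and $D$ of $b$ and a plane graph $G$ with at most $N$ edges. It asks for all distances in $G$ that are at most $D$. We start with $N=D=b^R$. An instance with $D=1$ is trivial, and one with $N=b$ is passed directly to the algorithm for graphs of size $O(b)$. Every other instance is reduced to $(G,N,D/b)$ and to instances $(G',N/b,D)$ for certain subgraphs $G'$, called \emph{regions}.

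To define the regions for a source $u$, take those walks from $u$ given by Lemma~\ref{lem:crude} that have length at most $bD$. For each vertex other than $u$ on these walks, consider an occurrence as close as possible to the beginning of a walk, and make the preceding vertex its parent. This gives a tree of depth at most $bD$ that contains all vertices within distance $D$ of $u$.

In the subgraph induced by the vertices of the tree, place a dummy vertex in each face, join it to all corners of the face, and attach it to the tree as a leaf. There are now at most $2N$ faces, each a triangle with one real edge. The duals of the nontree edges form a tree of degree at most~3. By Lemma~\ref{lem:log}(d), deleting $O(b)$ of them leaves components with at most $N/b$ triangles. The real edges of each component form a region.

Let $\Gamma$ be the union of the $O(b)$ tree paths from $u$ to the ends of the deleted edges, without dummy vertices. Triangles in different components are separated by the fundamental cycle of a deleted edge. Hence every path in the induced subgraph that has no inner vertex on $\Gamma$ lies in a single region.

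\begin{lemma}
\label{lem:estimate}
Given the solutions of $(G,N,D/b)$ and of the instances for all regions, estimates as in Lemma~\ref{lem:exact} can be computed in logarithmic space with one round of distance computations in planar graphs of size $b^{O(1)}$. The exponent is absolute.
\end{lemma}

\begin{proof}
Fix $u$ and $v$. Divide the paths of $\Gamma$ into $O(b^8)$ \emph{stretches} of length at most $D/b^6$, and add $\{u\}$ and $\{v\}$ as stretches. Choose one vertex of each stretch as a \emph{portal}. For each region and each pair of stretches, take a shortest path in the region between the two stretches, if there is one of length at most $D$. Make its ends and every $(D/b)$th vertex portals as well.

Let $F$ be the union of the canonical paths of $G$ between all portals at distance at most $D/b$. There are $b^{O(1)}$ of these paths, and any two have a connected or empty intersection. Suppressing the nonportal vertices of degree~2 therefore leaves a weighted planar graph with at most $b^c$ edges, for an absolute $c$. Round its weights up to multiples of $D/b^{c+5}$ and subdivide the edges accordingly. The result is an unweighted planar graph of size $b^{O(1)}$. Let $\tilde d(u,v)$ be the distance in it, converted back to the original unit and rounded down. Then
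\[
d(u,v)\le\tilde d(u,v)\le d_F(u,v)+D/b^5 .
\]

Suppose that $d(u,v)\le D$, and mark the vertices of a shortest path from $u$ to $v$ that lie in stretches. Starting at $u$, advance alternately to the last marked vertex within $\lceil D/(2b)\rceil$ edges and to the next marked vertex. This divides the path into $O(b)$ parts with marked ends. For a part of the first kind, the portals of the two stretches are within distance $D/b$ and so are joined in $F$ by a shortest path. A part of the second kind lies in one region and is no shorter than the path chosen for that region and its two stretches. In both cases $F$ joins the two portals with an excess of at most $2D/b^6$. Hence $\tilde d(u,v)\le d(u,v)+O(D/b^5)\le d(u,v)+D/b^4$.
\end{proof}

Lemmas~\ref{lem:estimate} and~\ref{lem:exact} together solve an instance from the solutions of its subinstances. Each subinstance divides $N$ or $D$ by $b$, so the nesting depth is at most $2R$ and there are polynomially many instances. The regions do not depend on the solution of any instance. We can therefore first generate all instances top-down, with at most $R$ successive applications of Lemma~\ref{lem:crude}, and then solve them bottom-up. For every fixed $\epsilon>0$ this gives
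\[
S(\ell)\le CR\cdot S(C\ell/R)+CRR'\cdot S(C\ell/R')+O(\ell^{1+\epsilon}),
\]
where $C$ is absolute and only the constant in the last term depends on $R$, $R'$ and $\epsilon$. Choose first $R$ and then $R'$ so large that
\[
C^{2+\epsilon}\bigl(R^{-\epsilon}+R\,(R')^{-\epsilon}\bigr)\le1/2 .
\]
By induction, $S(\ell)=O(\ell^{1+\epsilon})$.

Given all distances, we output the vertices of each component by increasing distance from its root, each with a neighbor closer to the root as its parent. We have proved the main result.

\begin{theorem}
\label{thm:main}
For every fixed $\epsilon>0$, a deterministic algorithm solves the BFS problem for undirected planar graphs with $n$ vertices using $O((\log n)^{1+\epsilon})$ bits of working memory.
\end{theorem}

\subsection{Weights and Cuts}

Suppose that the edges have nonnegative integer weights bounded by $n^{O(1)}$. Replace an edge of weight $w$ by a path of $nw+1$ edges. The new graph is planar and of polynomial size, and its shortest paths between original vertices are shortest paths of the weighted graph.

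For a minimum $s$-$t$ cut in a connected plane graph, fix a path from $s$ to $t$. A minimum cut corresponds to a shortest closed walk in the dual graph that crosses this path an odd number of times. Take two copies of the dual graph and let the edges that cross the path switch between the copies. The result is drawn on the double cover of the sphere branched at $s$ and $t$, which is again a sphere. The desired walk is a shortest path between the two copies of some dual vertex.

\begin{theorem}
\label{thm:weights}
For every fixed $\epsilon>0$, shortest paths and minimum $s$-$t$ cuts in undirected planar graphs with $n$ vertices and polynomially bounded nonnegative integer weights can be computed deterministically with $O((\log n)^{1+\epsilon})$ bits of working memory.
\end{theorem}

\end{document}
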